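\documentclass[letterpaper,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EV}{\mathbb{E}}
\newcommand{\con}{\mathfrak{m}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}

\title[Ergodicity of coexpanding on average systems]{A short proof of ergodicity for coexpanding on average random dynamical systems}
\author{Claude}
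\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of the theorem of DeWitt, Dolgopyat and Zhang that a conservative random dynamical system with a codimension $1$ hyperbolicity gap is ergodic. The proof compares a nonlocal perimeter of an invariant set at two scales, using Jensen's inequality and Plancherel's theorem. It involves no stable manifolds, Kakeya estimates or pseudodifferential operators, and it requires only coexpansion on average and $C^{1+\alpha}$ regularity.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we give an elementary proof of the ergodicity criterion of DeWitt, Dolgopyat and Zhang \cite{DDZ} for volume preserving random dynamics. We show that if covectors grow on average, then the boundary of an invariant set, measured at scale $\eps$, is smaller than any hypersurface. On a connected manifold this forces the set to be trivial.

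Let $M$ be a connected, closed smooth Riemannian manifold of dimension $d\ge2$, with Riemannian volume $\vol$. Let $\mu$ be a Borel probability measure on the group $\Diff^1_{\vol}(M)$ of volume preserving diffeomorphisms. We write $f^n_\omega$ for the composition of $n$ independent maps with law $\mu$, and $\EV$ for the expectation. A Borel set $A\subset M$ is \emph{$\mu$-almost surely invariant} if $\vol(fA\,\Delta\,A)=0$ for $\mu$-almost every $f$. We call $\mu$ \emph{ergodic} if each such set is null or conull.

For a linear map $L$ between Euclidean spaces, $\con(L)=\min_{|v|=1}|Lv|$ is its conorm. When $L$ is invertible, $L^{-*}\xi=\xi\circ L^{-1}$ is its action on covectors.

\begin{definition}[{\cite[Definition 1.1]{DDZ}}]\label{def:gap}
The measure $\mu$ has a \emph{codimension $1$ hyperbolicity gap} if for some $N\in\N$, every $x\in M$ and every hyperplane $E\subset T_xM$, the random map $L=D_xf^N_\omega$ satisfies
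\begin{equation}\label{eq:gap}
\EV\left[\log\con(L|E)-\log\left|P_{(LE)^\perp}Lu_E\right|\right]>0 .
\end{equation}
Here $u_E$ is a unit normal to $E$ and $P_V$ denotes orthogonal projection onto $V$.
\end{definition}

Our goal is the main theorem of \cite{DDZ}.

\begin{theorem}[{\cite[Theorem 1.2]{DDZ}}]\label{thm:main}
A compactly supported probability measure on $\Diff^\infty_{\vol}(M)$ with a codimension $1$ hyperbolicity gap is ergodic.
\end{theorem}

We use the gap only through the following consequence of it (see Lemma \ref{lem:gap}).

\begin{definition}[\cite{DD}]\label{def:coexp}
The measure $\mu$ is \emph{coexpanding on average} if for some $N\in\N$, every $x\in M$ and every unit covector $\xi\in T^*_xM$,
\begin{equation}\label{eq:coexp}
\EV\log\left|(D_xf^N_\omega)^{-*}\xi\right|>0 .
\end{equation}
\end{definition}

For $\alpha\in(0,1]$, call $\mu$ \emph{$C^{1+\alpha}$-bounded} if it is concentrated on a set of maps whose derivatives are uniformly bounded and uniformly $\alpha$-H\"older. Compactly supported measures on $\Diff^\infty_{\vol}(M)$ have this property. We prove the following stronger form of Theorem \ref{thm:main}.

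\begin{theorem}\label{thm:coexp}
If $\mu$ is $C^{1+\alpha}$-bounded and coexpanding on average, then $\mu$ is ergodic.
\end{theorem}

\begin{remark}
By the chain rule and independence, \eqref{eq:coexp} for $N$ implies \eqref{eq:coexp} for every multiple of $N$. So Theorem \ref{thm:coexp} applies to all convolution powers of $\mu$; that is, $\mu$ is totally ergodic. The same holds for the law of the inverse maps, since $f$ and $f^{-1}$ preserve the same sets. Hence, on a connected manifold, the total ergodicity assumed in \cite[Corollary 1.2]{DD} to obtain multiple exponential mixing and the central limit theorem is automatic.
\end{remark}

\subsection{Outline of the proof and paper}

We measure the boundary of a set $A$ at scale $\eps$ by the nonlocal perimeter
\[
\Per_\eps(A)=\int_A\int_{A^c}g_\eps(\dist(x,y))\,dy\,dx,
\]
where $g_\eps$ is the radial kernel with Fourier transform $(1+\eps^2|\xi|^2)^{-s}$ and $s>0$ is small. Consider first a linear model, in which $A\subset\R^d$ has finite measure and $L$ is a random matrix of determinant one. Then
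\[
\Per_\eps(LA)=(2\pi)^{-d}\int\left[1-(1+\eps^2|L^{-*}\xi|^2)^{-s}\right]|\widehat{1_A}(\xi)|^2\,d\xi .
\]
Coexpansion and Jensen's inequality show that, on average, $L$ increases the bracket at least as much as multiplying $\xi$ by a fixed $\kappa>1$ does. Thus $\Per_{\kappa\eps}(A)\le\EV\Per_\eps(LA)$. For an invariant set this would say that $\Per_\eps(A)$ does not decrease as the scale shrinks. But $\Per_\eps(A)\to0$ for every set, so $\Per_\eps(A)$ would vanish.

On a manifold we apply this argument in balls of radius $r=\eps^{1/4}$. Replacing the maps by their derivatives costs a factor $1+O(r^\alpha)$, and the cutoffs cost an additive error $O(\eps^2/r^2)$. Both errors are summable over the scales $\kappa^{-j}\eps$. The result is that an invariant set has $\Per_\eps(A)=O(\eps^{3/2})$, whereas $\Per_\eps(A)=o(\eps)$ only for trivial sets.

Section \ref{sec:gap} contains the linear algebra and the use of Jensen's inequality. Section \ref{sec:per} collects the properties of $\Per_\eps$, and Section \ref{sec:fourier} contains the use of Plancherel's theorem. In Section \ref{sec:main} we compare the two scales and prove both theorems.

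\subsection{Relationship with prior works}

Dolgopyat and Krikorian \cite{DK} proved stable ergodicity of random rotations of even-dimensional spheres by the Hopf argument, which needs nonzero Lyapunov exponents. Theorem \ref{thm:main} allows zero exponents, and is used in \cite{DDZ} to treat the odd-dimensional spheres. To our knowledge, the proof in \cite{DDZ} is the only earlier one. It has three main inputs. The first is the essential spectral gap of DeWitt and Dolgopyat \cite{DD}, proved with pseudodifferential operators, which puts invariant sets in a Sobolev space of small positive index. The second is quantitative Pesin theory for strong stable manifolds, including absolute continuity and non-concentration of their directions. The third is Tao's curved multilinear Kakeya estimate \cite{Tao}. We use none of these. Under coexpansion alone, \cite{DD} gives finitely many ergodic components and leaves ergodicity open.

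Several ideas below are borrowed. That the gap implies coexpansion is \cite[Lemma 1.4]{DDZ}, where it is credited to B\'enard; we include a proof. The idea of turning coexpansion into contraction of a small negative power of the frequency comes from \cite{DD}; see also \cite{Tsu}. Faure, Roy and Sj\"ostrand \cite[\S6]{FRS} proved mixing of conservative Anosov maps by using the escape of frequencies to show that eigenfunctions are regular, and our strategy is of the same kind. The criterion for triviality in Lemma \ref{lem:per}(2), with its proof by mollification, is a variant of the characterization of constant functions in \cite{BBM,Bre}. Quadratic partitions of unity are used as in the IMS localization formula \cite[\S3.1]{CFKS}.

What we add is the two-scale inequality of Proposition \ref{prop:scales}. Its weight is bounded, so it applies to every Borel set with no a priori regularity. Its linearization error is multiplicative, so it yields a decay rate better than $\eps$.

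\subsection{Notation}

We write $\dist$ for the Riemannian distance, $dx$ for $d\vol(x)$, and $A^c$ for the complement of $A$. The Fourier transform is $\widehat h(\xi)=\int h(v)e^{-i\xi\cdot v}dv$. The letter $C$ denotes constants that depend only on $M$ and $\mu$, unless stated otherwise, and may change from line to line. From now on $\mu$ is $C^{1+\alpha}$-bounded. Since $|\det D_xf^N_\omega|=1$, both $D_xf^N_\omega$ and its inverse are then uniformly bounded for fixed $N$.

\section{Codimension 1 gap and coexpansion}\label{sec:gap}

\begin{lemma}\label{lem:gap}
If $\mu$ has a codimension $1$ hyperbolicity gap, then it is coexpanding on average.
\end{lemma}

\begin{proof}
Let $\xi\in T_x^*M$ be a unit covector. Put $E=\ker\xi$, $L=D_xf^N_\omega$ and $h=|P_{(LE)^\perp}Lu_E|$. The covector $L^{-*}\xi$ vanishes on $LE$ and equals $\pm1$ on $Lu_E$, so $|L^{-*}\xi|=1/h$. By volume preservation, $1=h\,|\det(L|E)|\ge h\,\con(L|E)^{d-1}$. Hence
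\[
\log\con(L|E)-\log h\le\frac{d}{d-1}\log|L^{-*}\xi| .
\]
Taking expectations, we see that \eqref{eq:gap} implies \eqref{eq:coexp}.
\end{proof}

For the rest of the paper we assume that $\mu$ is coexpanding on average. We fix $N$ as in Definition \ref{def:coexp} and write $f=f^N_\omega$.

\begin{lemma}\label{lem:jensen}
There are $s>0$ and $\kappa>1$ such that for all $x\in M$ and $\xi\in T^*_xM$,
\begin{equation}\label{eq:jensen}
\EV\left[\left(1+|(D_xf)^{-*}\xi|^2\right)^{-s}\right]\le\left(1+\kappa^4|\xi|^2\right)^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\xi\ne0$. Put $L=D_xf$ and $X=\log(|L^{-*}\xi|/|\xi|)$. There is a constant $b$ with $|X|\le b$. The expectation in \eqref{eq:coexp} is continuous on the compact unit cotangent bundle, so there is a constant $\lambda\in(0,b]$ with $\EV X\ge\lambda$. Let $s=\lambda/(4b^2)$ and $\kappa=e^{\lambda/4}$. Then $|2sX|\le1$. Since $e^{-t}\le1-t+t^2$ for $|t|\le1$,
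\[
\EV e^{-2sX}\le1-2s\lambda+4s^2b^2=1-s\lambda\le\kappa^{-4s}.
\]
In other words, $\EV|L^{-*}\xi|^{-2s}\le(\kappa^2|\xi|)^{-2s}$.

The function $F(t)=(1+t^{-1/s})^{-s}$ is increasing and concave on $(0,\infty)$, because $F'(t)=(1+t^{1/s})^{-s-1}$. By Jensen's inequality,
\[
\EV F\left(|L^{-*}\xi|^{-2s}\right)\le F\left((\kappa^2|\xi|)^{-2s}\right),
\]
which is \eqref{eq:jensen}.
\end{proof}

\section{Some facts about nonlocal perimeters}\label{sec:per}

Fix $s$ and $\kappa$ from Lemma \ref{lem:jensen}. For $\rho,\eps>0$ let
\[
g(\rho)=\frac1{\Gamma(s)}\int_0^\infty(4\pi t)^{-d/2}e^{-\rho^2/4t}\,e^{-t}t^{s-1}\,dt,
\qquad g_\eps(\rho)=\eps^{-d}g(\rho/\eps).
\]
This is the classical Bessel kernel \cite[Ch.~V, \S3]{Ste}. It is an average of Gaussians, and integrating their Fourier transforms and second moments in $t$ gives
\begin{equation}\label{eq:bessel}
\int_{\R^d}g_\eps(|v|)e^{-i\xi\cdot v}\,dv=(1+\eps^2|\xi|^2)^{-s},
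\qquad
\int_{\R^d}g_\eps(|v|)|v|^2\,dv=2ds\,\eps^2 .
\end{equation}
In particular, $g_\eps(|v|)$ is a probability density. Since $g$ is positive and decreasing,
\begin{equation}\label{eq:mono}
g_\eps(\rho)\le\theta^dg_{\theta\eps}(\rho')\qquad\text{whenever }0<\rho'\le\theta\rho .
\end{equation}
The map $\exp_x$ sends $\{v\in T_xM:|v|=\dist(x,\exp_xv)\}$ onto $M$, and its Jacobian on this set is bounded uniformly in $x$. Changing variables and using \eqref{eq:bessel}, we get
\begin{equation}\label{eq:moments}
\int_Mg_\eps(\dist(x,y))\,\dist(x,y)^k\,dy\le C\eps^k,\qquad k=0,1,2 .
\end{equation}

\begin{definition}
The \emph{perimeter at scale $\eps$} of a Borel set $A\subset M$ is
\[
\Per_\eps(A)=\int_A\int_{A^c}g_\eps(\dist(x,y))\,dy\,dx .
\]
\end{definition}

It does not change when $A$ is modified by a null set.

\begin{lemma}\label{lem:per}
Let $A\subset M$ be a Borel set.
\begin{enumerate}
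\item $\Per_\eps(A)\to0$ as $\eps\to0$.
\item If $\Per_\eps(A)/\eps\to0$ as $\eps\to0$, then $A$ is null or conull.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the seminorms
\[
Q_\eps(u)=\iint_{M\times M}g_\eps(\dist(x,y))\,|u(x)-u(y)|\,dy\,dx,
\]
so that $Q_\eps(1_A)=2\Per_\eps(A)$. By \eqref{eq:moments}, $Q_\eps(u)\le C\|u\|_{L^1}$ for all $u\in L^1(M)$, and $Q_\eps(u)\le C\eps\operatorname{Lip}(u)$ for Lipschitz $u$. Lipschitz functions are dense in $L^1(M)$, so (1) follows.

For (2), let $z\in M$ and let $U\subset T_zM\cong\R^d$ be an open ball about $0$ on which $\exp_z$ is $2$-bi-Lipschitz. Put $u=1_A\circ\exp_z$ on $U$. Fix a smooth probability density $\psi$ supported in the unit ball, and let $\psi_\eps=\eps^{-d}\psi(\cdot/\eps)$. As $g\ge g(2)>0$ on $(0,2]$, for $v\ne w$ in $U$ we have
\[
|\nabla\psi_\eps(v-w)|\le C\eps^{-1}g_\eps(\dist(\exp_zv,\exp_zw)).
\]
Let $U'\subset U$ be compact. Since $\int\nabla\psi_\eps=0$, for small $\eps$ we obtain
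\[
\int_{U'}|\nabla(\psi_\eps*u)|\,dv
\le\int_{U'}\int_U|\nabla\psi_\eps(v-w)|\,|u(w)-u(v)|\,dw\,dv
\le\frac C\eps\Per_\eps(A).
\]
The right side tends to $0$, and $\psi_\eps*u\to u$ in $L^1_{\mathrm{loc}}(U)$. So $\nabla u=0$ in the sense of distributions. Thus $1_A$ is almost everywhere constant near each point of $M$, and (2) follows because $M$ is connected.
\end{proof}

\section{A Fourier estimate}\label{sec:fourier}

The next lemma shows that an inequality between the Fourier transforms of two kernels survives a smooth cutoff, up to an error of second order.

\begin{lemma}\label{lem:fourier}
Let $H\in L^1(\R^d)$ be real and even, with $\widehat H\le0$, $\widehat H(0)=0$ and $m=\int|H(v)||v|^2dv<\infty$. Then for every Borel set $S\subset\R^d$ and every real $\chi\in C^2_c(\R^d)$,
\[
\int_S\int_{S^c}H(v-w)\chi(v)\chi(w)\,dw\,dv\ge-\frac m2\,\|\chi\|_{L^1}\|D^2\chi\|_{L^\infty}.
\]
\end{lemma}

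\begin{proof}
Let $\phi=\chi1_S$. The left side equals $\langle\phi,H*\chi\rangle-\langle\phi,H*\phi\rangle$. By Plancherel's theorem,
\[
\langle\phi,H*\phi\rangle=(2\pi)^{-d}\int\widehat H\,|\widehat\phi|^2\le0 .
\]
Since $H$ is even and has integral zero,
\[
(H*\chi)(v)=\int H(w)\left[\chi(v-w)-\chi(v)+\nabla\chi(v)\cdot w\right]dw .
\]
By Taylor's formula this is at most $\frac m2\|D^2\chi\|_{L^\infty}$ in absolute value. As $\|\phi\|_{L^1}\le\|\chi\|_{L^1}$, the lemma follows.
\end{proof}

\section{Invariance implies small perimeter}\label{sec:main}

\begin{proposition}\label{prop:scales}
There are $C,\eps_0>0$ such that for every Borel set $A\subset M$ and every $0<\eps\le\eps_0$,
\begin{equation}\label{eq:scales}
\Per_{\kappa\eps}(A)\le\left(1+C\eps^{\alpha/4}\right)\EV\Per_\eps(fA)+C\eps^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $r=\eps^{1/4}$. We take $\eps_0$ small, depending only on $M$ and $\mu$.

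\medskip
\noindent\textbf{Step 1. Localization.}
Let $\{z_i\}$ be a maximal $r/2$-separated subset of $M$, and let $B_i$ be the open ball of radius $r$ about $z_i$. Each point of $M$ lies in at most $C$ of these balls. Fix a smooth $\beta\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$, and set
\[
\beta_i=\beta\left(\dist(z_i,\cdot)/r\right),\qquad\chi_i=\beta_i\Big/\Big(\sum_j\beta_j^2\Big)^{1/2}.
\]
The denominator is at least $1$ by maximality. So $\chi_i$ is smooth, nonnegative and supported in $B_i$, with $\sum_i\chi_i^2=1$ and $\|D^k\chi_i\|_{L^\infty}\le Cr^{-k}$ for $k\le2$. It follows that
\begin{equation}\label{eq:ims}
0\le1-\sum_i\chi_i(x)\chi_i(y)=\frac12\sum_i(\chi_i(x)-\chi_i(y))^2\le C\,\frac{\dist(x,y)^2}{r^2},
\end{equation}
because at most $C$ terms of the last sum are nonzero. Define
\begin{align*}
I_i&=\int_A\int_{A^c}g_{\kappa\eps}(\dist(x,y))\,\chi_i(x)\chi_i(y)\,dy\,dx,\\
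I_i(f)&=\int_A\int_{A^c}g_\eps(\dist(fx,fy))\,\chi_i(x)\chi_i(y)\,dy\,dx .
\end{align*}
Then
\begin{equation}\label{eq:loc}
\Per_{\kappa\eps}(A)\le\sum_iI_i+C\frac{\eps^2}{r^2},
\qquad
\sum_iI_i(f)\le\Per_\eps(fA).
\end{equation}
The first inequality follows from the upper bound in \eqref{eq:ims} and from \eqref{eq:moments}. The second follows from the lower bound in \eqref{eq:ims} and the fact that $f$ preserves volume.

\medskip
\noindent\textbf{Step 2. Linearization.}
Fix $i$ and write $z=z_i$ and $L=D_zf$. Identify $T_zM$ isometrically with $\R^d$. There is a number $\theta=1+Cr^\alpha$, independent of $i$ and $f$, such that for $|v|,|w|<r$ the points $x=\exp_zv$ and $y=\exp_zw$ satisfy
\begin{equation}\label{eq:chart}
|v-w|\le\theta\,\dist(x,y),\qquad
\dist(fx,fy)\le\theta\,|L(v-w)|,\qquad
\theta^{-1}\le|\det D_v\exp_z|\le\theta .
\end{equation}
Indeed, on balls of radius $O(r)$ exponential maps distort distances and volumes by a factor $1+O(r)$. This gives the first and third estimates. For the second, the derivative of $\tilde f=\exp_{fz}^{-1}\circ f\circ\exp_z$ is within $Cr^\alpha$ of $L$ on $\{|v|<r\}$. Since $\|L^{-1}\|\le C$,
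\[
|\tilde f(v)-\tilde f(w)|\le|L(v-w)|+Cr^\alpha|v-w|\le(1+Cr^\alpha)|L(v-w)|,
\]
and it remains to apply $\exp_{fz}$. We take $\eps_0$ so small that $\theta^2\le\kappa$.

Let $S=\{|v|<r:\exp_zv\in A\}$. Let $\chi=\chi_i\circ\exp_z$ on $\{|v|<r\}$, extended by zero to $\R^d$. For $h\in L^1(\R^d)$ put
\[
J[h]=\int_S\int_{S^c}h(v-w)\chi(v)\chi(w)\,dw\,dv,
\]
and consider the kernels
\[
h_0(v)=g_{\theta\kappa\eps}(|v|),\qquad h_f(v)=g_{\eps/\theta}(|Lv|).
\]
By \eqref{eq:mono} and the first two estimates in \eqref{eq:chart},
\[
g_{\kappa\eps}(\dist(x,y))\le\theta^dh_0(v-w),\qquad h_f(v-w)\le\theta^dg_\eps(\dist(fx,fy)).
\]
All integrands are nonnegative, so the Jacobian bound in \eqref{eq:chart} gives
\begin{equation}\label{eq:lin}
I_i\le\theta^{d+2}J[h_0],\qquad J[h_f]\le\theta^{d+2}I_i(f).
\end{equation}

\medskip
\noindent\textbf{Step 3. Averaging.}
Let $H=\EV h_f-h_0$, an even integrable function. We use \eqref{eq:bessel} with $|\det L|=1$, then Lemma \ref{lem:jensen} for the covector $\eps\xi/\theta$, and then $\theta^2\le\kappa$:
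\begin{align*}
\EV\,\widehat{h_f}(\xi)
&=\EV\left[\left(1+\theta^{-2}\eps^2|L^{-*}\xi|^2\right)^{-s}\right]
\le\left(1+\kappa^4\theta^{-2}\eps^2|\xi|^2\right)^{-s}\\
&\le\left(1+\theta^2\kappa^2\eps^2|\xi|^2\right)^{-s}=\widehat{h_0}(\xi),
\end{align*}
with equality at $\xi=0$. So $\widehat H\le0$ and $\widehat H(0)=0$. By \eqref{eq:bessel} and $\|L^{-1}\|\le C$, we have $\int|H(v)||v|^2dv\le C\eps^2$. Also $\|\chi\|_{L^1}\le C\vol(B_i)$ and $\|D^2\chi\|_{L^\infty}\le Cr^{-2}$. Lemma \ref{lem:fourier} therefore gives
\[
J[h_0]\le\EV J[h_f]+C\frac{\eps^2}{r^2}\vol(B_i).
\]
Together with \eqref{eq:lin}, this shows that
\[
I_i\le\theta^{2d+4}\,\EV I_i(f)+C\frac{\eps^2}{r^2}\vol(B_i).
\]
Now sum over $i$, using \eqref{eq:loc} and $\sum_i\vol(B_i)\le C$. Since $\theta^{2d+4}\le1+C\eps^{\alpha/4}$ and $\eps^2/r^2=\eps^{3/2}$, we obtain \eqref{eq:scales}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coexp}]
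Let $A$ be $\mu$-almost surely invariant. Almost surely, $fA=f^N_\omega A$ differs from $A$ by a null set, so $\EV\Per_\eps(fA)=\Per_\eps(A)$ for every $\eps$. Fix $\eps\le\eps_0$ and let $\eps_j=\kappa^{-j}\eps$. By Proposition \ref{prop:scales},
\[
\Per_{\eps_{j-1}}(A)\le\left(1+C\eps_j^{\alpha/4}\right)\Per_{\eps_j}(A)+C\eps_j^{3/2},\qquad j\ge1 .
\]
The product $\prod_{j\ge1}(1+C\eps_j^{\alpha/4})$ is bounded independently of $\eps$, and $\sum_{j\ge1}\eps_j^{3/2}\le C\eps^{3/2}$. Iterating, we get
\[
\Per_\eps(A)\le C\Per_{\eps_n}(A)+C\eps^{3/2}
\]
with $C$ independent of $n$ and $\eps$. By Lemma \ref{lem:per}(1), letting $n\to\infty$ gives $\Per_\eps(A)\le C\eps^{3/2}$. By Lemma \ref{lem:per}(2), $A$ is null or conull.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The measure is $C^{1+\alpha}$-bounded because its support is compact, and it is coexpanding on average by Lemma \ref{lem:gap}. So Theorem \ref{thm:coexp} applies.
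\end{proof}

\end{document}
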